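\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\m}{\setminus}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{char}

\title[Automorphism groups of fields]{On automorphism groups of algebraically
closed and pseudofinite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
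We determine the groups that act faithfully on algebraically closed fields, and
the groups that occur as automorphism groups of pseudofinite fields. A group of
cardinality at most the continuum embeds in $\Aut(\C)$ if and only if it has a
torsion-free subgroup of index at most two in which the centralizer of each
involution is left-orderable. For almost all complete theories of pseudofinite
fields of characteristic zero, the automorphism groups of the models are exactly
the torsion-free groups.
\end{abstract}

\maketitle

\section{Introduction}

A field is quasi-finite if it is perfect and its absolute Galois group is $\Zh$.
It is pseudofinite if moreover it is PAC, that is, if every absolutely irreducible
variety over it has a rational point; Ax \cite{Ax} proved that these conditions
axiomatize the infinite fields satisfying all sentences true in finite fields. A
group acting on such a field lifts to an extension by $\Zh$ acting on the
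algebraic closure. The symmetries of pseudofinite fields are therefore tied to
those of algebraically closed fields, and we ask which groups occur in each case.

Two restrictions are known. By the Artin--Schreier theorem, a nontrivial
automorphism of finite order of an algebraically closed field is an involution,
and its fixed field is real closed. Beyarslan and Hrushovski \cite{BH} discovered
that for almost all pseudofinite fields, an automorphism fixing an elementary
submodel has no nontrivial finite orbit, just as if the field were ordered.
Beyarslan and Chatzidakis \cite{BC} showed that in the remaining cases the finite
Galois groups arising over an elementary submodel are abelian.

In the other direction, every left-orderable group acts faithfully on a model of
any theory with infinite models \cite{EM,Rabin}, and projective and real
projective profinite groups are absolute Galois groups \cite{LvdD,HJ}. Every group
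is the automorphism group of some field \cite{FK,KS}, but an action on a field
need not lift to the algebraic closure, even for $\Z^2$. For example, complex
conjugation and $x\mapsto -x$ commute on $\C(x)$, and no lifts of them commute on
$\sqrt x$. Commuting lifts in particular situations are constructed in \cite{BH}
and, by means of inertia groups, in \cite{BK}.

We prove the converse of the Artin--Schreier theorem for arbitrary groups
(Theorem \ref{acf}). Every torsion-free group acts faithfully on an algebraically
closed field, in any characteristic. A group with torsion does so if and only if
it has a torsion-free subgroup of index two in which the centralizer of each
involution is left-orderable. In particular this identifies all subgroups of
$\Aut(\C)$ of cardinality at most $2^{\aleph_0}$, up to isomorphism. To our
knowledge the torsion-free case is already new.

In \S\ref{psf} we show that the automorphism groups of pseudofinite fields are
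exactly the quotients $E/N$, where $E$ is one of the groups just described and
$N\cong\Zh$ is a normal subgroup inverted by every involution. In characteristic
zero we obtain the answer for each complete theory separately (Theorem
\ref{main}). For almost all of them it is the class of torsion-free groups
(Corollary \ref{almost}). In \S\ref{tourn} we show that the restriction found in
\cite{BH} is the only restriction on permutation groups in those fields. Thus
pseudofinite fields break strictly less symmetry than real closed fields, whose
automorphism groups are left-orderable.

The proofs lift an action from $k(X)$ to its algebraic closure by induction on the
number of variables on which an element depends. At each step the problem reduces
to the stabilizers of finite subsets of $X$.

\section{Independent Systems of Fields}

We write $K^a$ for the algebraic closure of a field $K$, and $K^H$ for the fixed
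field of a group $H$. Let $k$ be algebraically closed, $X$ a set of
indeterminates, and $\Om=k(X)^a$. The letters $S,V$ denote finite subsets of $X$.
Put $\Om_S=k(S)^a\subseteq\Om$. Since $\Om_S\cap\Om_V=\Om_{S\cap V}$, for each
$z\in\Om$ there is a least $S$ with $z\in\Om_S$, the \emph{support} of $z$.

For $S\ne\emptyset$, let $B_S$ be the field generated by $S$ and the fields
$\Om_V$, $V\subsetneq S$, and let $\Gamma_S=\Aut(\Om_S/B_S)$. Let $L_n$ be the
field generated by $X$ and the fields $\Om_S$, $|S|\le n$. The $L_n$ are normal
extensions of $L_0=k(X)$, with union $\Om$.

The first lemma is a known property of independent systems; compare
\cite[XII.2]{Shelah}, the generalized independence theorem of \cite{CH}, and
$n$-uniqueness in \cite{H}. We include a proof.

\begin{lemma}\label{product}
For $n\geq 1$, restriction is an isomorphism
$$\Aut(L_n/L_{n-1})\longrightarrow\prod_{|S|=n}\Gamma_S .$$
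\end{lemma}

\begin{proof}
The map is injective and its image is closed, so it suffices to show that the
image contains each factor. Fix $S$, and let $D$ be generated by $X$ and the
$\Om_V$ with $V\not\supseteq S$. Then $D$ contains $L_{n-1}$, and $\Om_V$ for
every other set $V$ of size $n$. So it is enough to prove that $\Om_S$ and $D$ are
linearly disjoint over $B_S$.

Suppose $\sum d_iz_i=0$ with $z_i\in\Om_S$, $d_i\in D$, $d_1\neq0$. We may assume
$d_i\in B_S[b_1,\dots,b_r]$, where $b_j\in\Om_{V_j}$ and $V_j\not\supseteq S$. Let
$c_j$ be the leading coefficient of a nonzero polynomial over $k[V_j]$ vanishing
at $b_j$, and let $Y=\bigcup V_j\m S$. The domain
$$R=\Om_S[Y,b_1,\dots,b_r,(d_1c_1\cdots c_r)^{-1}]$$
is finitely generated over the polynomial ring $\Om_S[Y]$. Hence every
specialization of $Y$ in $\Om_S$ outside some hypersurface extends to $R$. As $k$
is infinite, there is an $\Om_S$-homomorphism $\varphi:R\to\Om_S$ with
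$\varphi(Y)\subseteq k$. Since $\varphi(c_j)\ne0$, the element $\varphi(b_j)$ is
algebraic over $k(V_j\cap S)$, and so lies in $B_S$. Thus
$\sum\varphi(d_i)z_i=0$ is a nontrivial relation over $B_S$.
\end{proof}

Let a group $E$ act on $k$ and on $X$, hence on $k(X)$. Write $E_S$ for the
setwise stabilizer of $S$. An \emph{action of level $n$} is an action of $E$ on
$L_n$ extending the one on $k(X)$. Under such an action, $g$ maps $\Om_S$ onto
$\Om_{gS}$ if $|S|\le n$, and $B_S$ onto $B_{gS}$ if $|S|\le n+1$. The next
statement is a form of Shapiro's lemma.

\begin{lemma}\label{glue}
Let $\rho$ be an action of level $n-1$, and let $\mathcal S$ be a set of
representatives for the $E$-orbits of subsets of $X$ of size $n$.
\begin{enumerate}
\item For each $S\in\mathcal S$, let $\rho_S$ be an action of $E_S$ on $\Om_S$
agreeing with $\rho$ on $B_S$. Then some action of level $n$ extends $\rho$ and
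all the $\rho_S$.
\item Let $\rho',\rho''$ be actions of level $n$ extending $\rho$. Suppose that
for each $S\in\mathcal S$ the two actions of $E_S$ on $\Om_S$ are conjugate by an
element of $\Gamma_S$. Then $\rho',\rho''$ are conjugate by an element of
$\Aut(L_n/L_{n-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $V$ in the orbit of $S\in\mathcal S$, choose $g_V\in E$ with $g_VS=V$, and
an isomorphism $\theta_V:\Om_S\to\Om_V$ agreeing with $\rho(g_V)$ on $B_S$. Take
$g_S=1$ and $\theta_S=\mathrm{id}$. For $g\in E$ put
$$\alpha_{g,V}=\theta_{gV}\circ\rho_S(g_{gV}^{-1}gg_V)\circ\theta_V^{-1}:
\Om_V\to\Om_{gV}.$$
This agrees with $\rho(g)$ on $B_V$, and
$\alpha_{gh,V}=\alpha_{g,hV}\alpha_{h,V}$. If $\tilde g$ is any extension of
$\rho(g)$ to $\Om$, then $\tilde g^{-1}\alpha_{g,V}\in\Gamma_V$. By Lemma
\ref{product}, a unique automorphism of $L_n$ extends $\rho(g)$ and all the
$\alpha_{g,V}$. By uniqueness, these automorphisms form an action.

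(2) Say $\rho'(g)\gamma_S=\gamma_S\rho''(g)$ on $\Om_S$ for $g\in E_S$. For
arbitrary $g\in E$, the element
$\gamma_{gS}=\rho'(g)\gamma_S\rho''(g)^{-1}$ of $\Gamma_{gS}$ then depends only on
$gS$. By Lemma \ref{product} these elements have a common extension
$\gamma\in\Aut(L_n/L_{n-1})$, and $\rho'(g)\gamma=\gamma\rho''(g)$ for all $g$.
\end{proof}

If $E$ is torsion-free and acts freely on $X$, then $E_S=1$ for all
$S\neq\emptyset$. So (1) already shows that the action of $E$ lifts to $\Om$.

\subsection{Inertia: rational points, square roots}

The next three lemmas say that $\Gamma_S$ is large. They are not needed until
\S\ref{psf}. Fix $t\in S$ and put $S'=S\m\{t\}$, $C=\Om_{S'}$, so that
$\Om_S=C(t)^a$. By a \emph{place} we mean a place $\pi:\Om_S\to C\cup\{\infty\}$
which is the identity on $C$. Its inertia group consists of the
$\tau\in\Aut(\Om_S/C(t))$ with $\pi\tau=\pi$. Call $\pi$ \emph{interior} if
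$\pi(t)$ is finite and has support $S'$.

\begin{lemma}\label{inertia}
The inertia group of an interior place is contained in $\Gamma_S$.
\end{lemma}

\begin{proof}
The field $B_S$ is generated by $C(t)$ and the $\Om_{S\m\{s\}}$, $s\in S'$. An
interior place $\pi$ maps $S\m\{s\}$ to a tuple algebraically independent over
$k$. So its valuation is trivial on $\Om_{S\m\{s\}}$, and $\pi$ is injective
there. An element $\tau$ of the inertia group preserves this field and satisfies
$\pi\tau=\pi$, hence fixes it pointwise.
\end{proof}

\begin{lemma}\label{points}
Suppose $S'\neq\emptyset$, and let $w=\sum_{s\in S'}s$. Let $f\in C[Z,Y]$ be
irreducible, with $\partial f/\partial Y\neq0$. Then there are integers
$a,b\geq1$ such that for $u=w^a+(t+w^b)^{-1}$ the polynomial $f(u,Y)$ is
irreducible over $B_S$.
\end{lemma}

\begin{proof}
The splitting field of $f$ over $C(Z)$ is Galois and has finitely many branch
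points. Choose $a$ so that $w^a$ is not one of them. In the coordinate
$(Z-w^a)^{-1}$ the branch points are then elements $\beta_1,\dots,\beta_r$ of
$C$. So the splitting field $D$ of $f(u,Y)$ over $C(u)=C(t)$ is branched only at
the points $t=\beta_j-w^b$.

If $s\in S'$ and $b\neq b'$, then $w^b-w^{b'}\notin\Om_{S'\m\{s\}}$. Hence for all
but finitely many $b$, each $\beta_j-w^b$ has support $S'$. Choose such a $b$.
Since $C(t)$ has no proper unramified extension, $\Gal(D/C(t))$ is generated by
the inertia groups above the branch points. These are images of inertia groups of
interior places. By Lemma \ref{inertia}, $\Gamma_S$ maps onto $\Gal(D/C(t))$, so
it is transitive on the roots of $f(u,Y)$.
\end{proof}

For $m\geq1$ put $a_m=2^{m!}$.

\begin{lemma}\label{roots}
Assume $\ch(k)=0$. Let $W,Z$ be finite subsets of $\Om_S$, all elements of $Z$
having support $S$. For every $z\in Z$ and all sufficiently large $m$, some
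$\tau\in\Gamma_S$ fixes $W\cup Z$ pointwise, moves $\sqrt{z-a_m}$, and fixes
$\sqrt{z'-a_{m'}}$ whenever $z'\in Z$ and $(z',m')\neq(z,m)$.
\end{lemma}

\begin{proof}
The elements of $Z$ are transcendental over $C$. Choose places $\pi_m$ with
$\pi_m(z)=a_m$. Their restrictions to the function field $D=C(t,W,Z)$ are
distinct. So for large $m$, the place $\pi_m$ is finite at $t$ and on $Z$, and
$z-a_m$ is a uniformizer for it in $D$.

\smallskip\noindent{\bf Claim 1:} For large $m$, the place $\pi_m$ is interior.

Let $P\in k[S,Y]$ be irreducible with $P(S,z)=0$. It involves every variable in
$S$. Given $s\in S'$, write $P=\sum_jP_js^j$, and regard the $P_j$ as polynomials
in $t,Y$ over $K=k(S'\m\{s\})$. By Gauss's lemma they have no common factor, so
they have finitely many common zeros over $K^a$. If $\pi_m(t)\in K^a$, then
$(\pi_m(t),a_m)$ is one of these zeros, because $s$ is transcendental over $K$.
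This happens for finitely many $m$.

\smallskip\noindent{\bf Claim 2:} If $z'\in Z$ and $z'\ne z$, then for large $m$
we have $\pi_m(z')\ne a_{m'}$ for all $m'$.

Let $Q\in C[Y,Y']$ be irreducible with $Q(z,z')=0$. It involves both variables and
is not a multiple of $Y-Y'$. We show that $Q(a_m,a_{m'})=0$ for only finitely many
pairs. Embed the field generated by the coefficients in $\C$. As $Q(Y,Y)\neq0$,
there are finitely many pairs with $m=m'$. Each $Q(Y,a_{m'})$ is a nonzero
polynomial, and for large $m'$ its roots have absolute value at most $a_{m'}^d$,
with $d$ fixed. But $a_m\geq a_{m'}^{m'+1}$ when $m>m'$. So there are finitely
many pairs with $m>m'$, and likewise with $m<m'$.

\smallskip
For large $m$ the extension $D(\sqrt{z-a_m})/D$ is ramified at $\pi_m$, so some
$\tau$ in the inertia group of $\pi_m$ fixes $D$ and moves $\sqrt{z-a_m}$. By
Claim 2 all the other elements $z'-a_{m'}$ are units at $\pi_m$, so $\tau$ fixes
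their square roots. By Claim 1 and Lemma \ref{inertia}, $\tau\in\Gamma_S$.
\end{proof}

\section{Admissible Groups}\label{adm}

This section contains the classification for algebraically closed fields. We carry
along a normal subgroup $N$, which will become the absolute Galois group of a
pseudofinite field in \S\ref{psf}.

\begin{definition}
A group $E$ is \emph{admissible} if it has a torsion-free subgroup $E^+$ of index
at most $2$, and $C_E(\iota)/\langle\iota\rangle$ is left-orderable for every
involution $\iota\in E$. An \emph{admissible pair} $(E,N)$ consists of an
admissible group and a normal subgroup, trivial or isomorphic to $\Zh$, on which
every involution of $E$ acts by inversion.
\end{definition}

Finite subgroups of an admissible group have order at most $2$, and
$C_E(\iota)/\langle\iota\rangle\cong C_{E^+}(\iota)$. We topologize $E$ by making
$N$ an open profinite subgroup. An action on a field is \emph{continuous} if each
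element is fixed by a subgroup of finite index in $N$.

\begin{proposition}\label{necessary}
A group acting faithfully on an algebraically closed field is admissible, and is
torsion-free if the characteristic is positive. If $F$ is quasi-finite,
$G\le\Aut(F)$, and $E$ is the group of all extensions of elements of $G$ to $F^a$,
then $(E,\Gal(F^a/F))$ is an admissible pair.
\end{proposition}

\begin{proof}
By Artin--Schreier, a nontrivial element of finite order is an involution $\iota$
with real closed fixed field $R$. So it can exist only in characteristic zero, and
it moves $\sqrt{-1}$. Let $E^+$ be the stabilizer of $\sqrt{-1}$. The group
$C_E(\iota)/\langle\iota\rangle$ acts faithfully on the ordered set $R$, so it is
left-orderable.

Let $N=\Gal(F^a/F)$. An element of $N$ commuting with $\iota$ acts on $R$ with
finite orbits and preserves the order, so it fixes $R$. As $N$ is torsion-free,
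this element is trivial. For any $\nu\in N$ this applies to
$\nu\cdot\iota\nu\iota$. Hence $\iota$ inverts $N$.
\end{proof}

Our first main result is the converse.

\begin{theorem}\label{acf}
Let $K$ be an algebraically closed field of infinite transcendence degree, and $G$
a group with $|G|\le|K|$. If $\ch(K)=0$, then $G$ embeds in $\Aut(K)$ if and only
if it is admissible. If $\ch(K)>0$, then $G$ embeds in $\Aut(K)$ if and only if it
is torsion-free.
\end{theorem}

We first describe the stabilizers that will occur. We use Serre's theorem
\cite{Serre} that a torsion-free profinite group has the same cohomological
dimension as its open subgroups.

\begin{lemma}\label{compact}
Let $(E,N)$ be an admissible pair with $N\cong\Zh$, and let $N\le U\le E$ with
$[U:N]$ finite. If $U$ is torsion-free, then it is projective and its Sylow
subgroups are procyclic. Otherwise $U=A\rtimes\langle\iota\rangle$, where
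$N\le A\cong\Zh$ and the involution $\iota$ inverts $A$.
\end{lemma}

\begin{proof}
In the first case $U$ has cohomological dimension $1$, so it is projective. A
Sylow $p$-subgroup is free pro-$p$ with an open subgroup $\Z_p$, hence is $\Z_p$.

Suppose $U$ contains an involution $\iota$, and let $A=C_U(N)$. It contains no
involution, so it is torsion-free. Its centre has finite index, so by Schur's
theorem its commutator subgroup is finite, hence trivial. Raising to the power
$[A:N]$ embeds $A$ in $N$ as an open subgroup. Thus $A\cong\Zh$ and $\iota$
inverts $A$. The coset $A\iota$ consists of involutions, which form two
$A$-conjugacy classes; in particular $A\le E^+$. Since $U/A\le\Aut(N)$ is abelian,
$U$ permutes these two classes. The group $C_U(\iota)$ meets $N$ trivially, so it
is finite and equals $\langle\iota\rangle$. Therefore
$[U:A\langle\iota\rangle]\le2$.

It follows that $U=AP$, where $P$ is a Sylow $2$-subgroup containing $\iota$. The
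group $P^+=P\cap E^+$ is torsion-free with open subgroup $P\cap N\cong\Z_2$. So
$P^+\cong\Z_2$, and $\iota$ inverts it. For $u\in P^+$ the element $u\iota$ is
then an involution and inverts $N$, whence $u\in A$. So
$U=A\langle\iota\rangle$.
\end{proof}

In the second case $U$ is the free profinite product of $\langle\iota\rangle$ and
$\langle a\iota\rangle$, where $a$ is a topological generator of $A$. Every
involution of $U$ is conjugate to $\iota$ or $a\iota$. We call these two the
\emph{basic involutions} of $U$. If $U$ has order $2$, its generator is its only
basic involution.

\subsection{The construction}\label{constr}

Fix an admissible pair $(E,N)$, and a continuous action of $E$ on an algebraically
closed field $k$ in which no involution acts trivially. Put $G=E/N$, let
$\kappa\geq|G|+|k|$ be a cardinal, and let $X=G\times\kappa$, with $E$ acting by
left multiplication on the first coordinate. For $S\neq\emptyset$, the group $E_S$
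contains $N$ with finite index.

Call an action of level $n$ \emph{good} if it is continuous and, for each
involution $\iota$, its restriction to $C_E(\iota)$ extends to an action of
$C_E(\iota)$ on $\Om$.

\begin{lemma}\label{start}
The action of level $0$ is good.
\end{lemma}

\begin{proof}
Continuity is clear. Let $\iota$ be an involution and $H=C_E(\iota)$. The fixed
field $R$ of $\iota$ in $k$ is real closed. We have
$H=H^+\times\langle\iota\rangle$, where the stabilizer $H^+$ of $\sqrt{-1}$ is
left-orderable. As $H\cap N=1$, the group $H$ acts freely on $X$. Let $Y$ consist
of the images under $H^+$ of
$$x+\iota x\qquad\text{and}\qquad\sqrt{-1}\,(x-\iota x),$$
where $x$ runs over representatives of the $H$-orbits. Then $Y$ is algebraically
independent over $k$, it is fixed pointwise by $\iota$, and
$k(X)=R(Y)(\sqrt{-1})$.

Since $H^+$ acts freely on $Y$, it preserves a linear order on $Y$. Order the
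monomials lexicographically, and order $R(Y)$ by the signs of leading
coefficients. This ordering is $H^+$-invariant, so the action of $H^+$ extends
uniquely to the real closure. Adjoining $\sqrt{-1}$, with $\iota$ acting by
conjugation, gives the required action of $H$.
\end{proof}

Let $\rho$ be a good action of level $n-1$. From each conjugacy class of
involutions choose one, $\iota$, and an action $\lambda_\iota$ of $C_E(\iota)$ on
$\Om$ extending $\rho$. For $g\in E$ define
$$J(g\iota g^{-1})=\{\tilde g\,\lambda_\iota(\iota)\,\tilde g^{-1}:\
\tilde g\in\Aut(\Om)\text{ extends }\rho(g)\}.$$
This depends only on $g\iota g^{-1}$. Indeed, if $g$ is replaced by $gh$ with
$h\in C_E(\iota)$, then $\tilde g$ is replaced by $\tilde g\lambda_\iota(h)$, and
$\lambda_\iota(h)$ commutes with $\lambda_\iota(\iota)$. Thus to every involution
$\iota\in E$ we have attached an $\Aut(\Om/L_{n-1})$-conjugacy class $J(\iota)$ of
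involutions extending $\rho(\iota)$, and
\begin{equation}\label{equiv}
\tilde g\,J(\iota)\,\tilde g^{-1}=J(g\iota g^{-1})\qquad
\text{whenever $\tilde g$ extends $\rho(g)$.}
\end{equation}

Let $|S|=n$. For an involution $\iota\in E_S$, let $J_S(\iota)$ be the set of
restrictions to $\Om_S$ of members of $J(\iota)$. By Lemma \ref{product} it is a
$\Gamma_S$-conjugacy class. A \emph{local extension} of $\rho$ at $S$ is a
continuous action $\rho_S$ of $E_S$ on $\Om_S$, agreeing with $\rho$ on $B_S$,
such that $\rho_S(\iota)\in J_S(\iota)$ for every involution $\iota\in E_S$.

\begin{lemma}\label{local}
Local extensions exist. More precisely, let $U=E_S$.
\begin{enumerate}
\item Suppose $U$ is torsion-free and $B_S\subseteq K\subseteq\Om_S$. Any
continuous action of $U$ on the field $K$ agreeing with $\rho$ on $B_S$ is the
restriction of a local extension.
\item If $U$ has torsion, any choice of a member of $J_S(\iota)$ for each basic
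involution $\iota$ defines a local extension.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The extension $K/K^U$ is Galois. Since $U$ is projective (or trivial, if
$N=1$), the map $U\to\Gal(K/K^U)$ lifts to $\Aut(\Om_S/K^U)$.

(2) The chosen involutions lie in the profinite group $\Aut(\Om_S/B_S^U)$, so they
define a continuous action $\rho_S$ of $U$, which agrees with $\rho$ on $B_S$. By
Lemma \ref{product}, $\rho_S(u)$ and $\rho(u)$ have a common extension to $\Om$
for each $u\in U$. Every involution of $U$ is conjugate to a basic one, so
\eqref{equiv} gives the remaining condition.
\end{proof}

\begin{proposition}\label{step}
Choose any local extension at each member of a set of representatives for the
orbits of sets of size $n$. Then the action $\rho'$ of level $n$ given by Lemma
\ref{glue}(1) is good.
\end{proposition}

\begin{proof}
By conjugation and \eqref{equiv}, $\rho'$ induces a local extension at every set
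$S$ of size $n$. In particular it is continuous. It suffices to check the other
condition for a chosen representative $\iota$ of a conjugacy class. Let
$H=C_E(\iota)$. It acts freely on $X$, so $H_S$ is finite, and therefore
$H_S\le\langle\iota\rangle$. If $\iota\in H_S$, the restrictions to $\Om_S$ of
$\rho'(\iota)$ and $\lambda_\iota(\iota)$ both lie in $J_S(\iota)$, so they are
$\Gamma_S$-conjugate. Apply Lemma \ref{glue}(2) to the group $H$. We obtain
$\gamma\in\Aut(L_n/L_{n-1})$ with $\rho'(h)=\gamma\lambda_\iota(h)\gamma^{-1}$ on
$L_n$ for all $h\in H$. Once $\gamma$ is extended to $\Om$, the right side is an
action of $H$ on $\Om$.
\end{proof}

By induction on $n$, the action of $E$ on $k(X)$ extends to a continuous action on
$\Om$. We are free to choose the representatives and the local extensions at each
level.

\begin{proof}[Proof of Theorem \ref{acf}]
Necessity is Proposition \ref{necessary}. Conversely take $E=G$, $N=1$,
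$\kappa=|K|$, and let $k$ be the algebraic closure of the prime field. If $G$ is
torsion-free, let it act trivially on $k$. Otherwise let it act through $G/G^+$ by
complex conjugation. The construction gives an action on $\Om\cong K$, which is
faithful because it is faithful on $X$.
\end{proof}

\section{Automorphism Groups of Pseudofinite Fields}\label{psf}

Let $T$ be a complete theory of pseudofinite fields, with prime field $k_0$. For
$F\models T$ put $\Lambda_T=\Gal(k_0^a/F\cap k_0^a)$. By \cite{Ax}, the conjugacy
class of this procyclic subgroup of $\Gal(k_0^a/k_0)$ depends only on $T$, and
determines $T$.

\begin{theorem}\label{main}
For any group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ acts faithfully on a model of $T$.
\item There are an admissible pair $(E,N)$ with $N\cong\Zh$ and $E/N\cong G$, and
a continuous homomorphism $\varphi:E\to\Gal(k_0^a/k_0)$, such that
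$\varphi(N)=\Lambda_T$ and $\ker\varphi$ is torsion-free.
\end{enumerate}
In characteristic zero they are also equivalent to:
\begin{enumerate}
\item[(3)] $G\cong\Aut(F)$ for some $F\models T$.
\end{enumerate}
\end{theorem}

We keep the setting of \S\ref{constr}, with $N\cong\Zh$, and fix a topological
generator $\si$ of $N$. The sets $G\times\{i\}$, $i<\kappa$, are the \emph{layers}
of $X$. Call $S$ \emph{free} if $E_S=N$. This holds whenever some layer contains
exactly one point of $S$. A local extension at a free set is the same thing as an
arbitrary extension of $\si$ from $B_S$ to an automorphism of $\Om_S$.

To exclude unwanted automorphisms we will code a coloured graph in the field. The
idea of coding a graph is taken from \cite{FK,KS}; here the colours are patterns
of squares. Partition the positive integers into infinite sets $I_0,I_1,\dots$. In
characteristic zero, say that an element $z$ fixed by $\si$ has \emph{label}
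$\ell$ if the set
$$q(z)=\{m:\ \si\text{ moves }\sqrt{z-a_m}\,\}$$
differs from $I_\ell$ by a finite set. If $q(z)$ is finite or cofinite, $z$ has no
label.

\begin{lemma}\label{labels}
Assume $k$ is countable of characteristic zero. Given a local extension at $S$ and
a finite set $W\subseteq\Om_S$, there is a local extension agreeing with it on $W$
and having the following property.
\begin{enumerate}
\item If $S$ is free, the $\si$-fixed elements with support $S$ all have labels,
and these are pairwise distinct. The labels are at least $4$, except that we may
prescribe a label $\le3$ for one given such element of $B_S$.
\item If $S$ is not free, no $\si$-fixed element with support $S$ has a label.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U=E_S$ and $\Delta=\Gal(\Om_S/B_S^U)$. The group $\Delta$ preserves $k$ and
$S$ and has finite orbits; we may assume that it preserves $W$. List as
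$O_1,O_2,\dots$ the $\Delta$-orbits of elements with support $S$. For such an
element $z$ choose square roots $r_{z,m}$ of $z-a_m$, and put
$$K_j=B_S\bigl(W,\ r_{z,m}:\ z\in O_1\cup\dots\cup O_j,\ m\geq1\bigr).$$
These fields are $\Delta$-invariant. Their union is $\Om_S$, since for any
$b\in\Om_S$ the element $b+c\sum_{s\in S}s$ has support $S$ for some integer $c$.
Starting with the given $\rho_0$, we construct local extensions $\rho_j$ such that
$\rho_j$ agrees with $\rho_{j-1}$ on $K_{j-1}$ and gives the elements of $O_j$ the
required behaviour.

Apply Lemma \ref{roots} to $W$ and $O_1\cup\dots\cup O_j$. For a large $m_0$, the
$\Delta$-invariant field $K=K_{j-1}(O_j,\ r_{z,m}: z\in O_j,\ m<m_0)$ has the
following property: $\Gal(K_j/K)$ consists of all changes of sign of the $r_{z,m}$
with $z\in O_j$, $m\geq m_0$. Indeed this group is compact and contains each single
change of sign. From now on $z\in O_j$ and $m\ge m_0$. We modify $\rho_{j-1}$
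without changing it on $K$, according to cases.

\begin{itemize}
\item $S$ is free. Assign distinct unused labels $\ell(z)\geq 4$ to the
$\si$-fixed elements of $O_j$, except that the given element, if it lies in $O_j$,
receives its prescribed label. Compose $\si$ with an element of $\Gal(\Om_S/K)$ so
that, for these $z$, it moves $r_{z,m}$ exactly when $m\in I_{\ell(z)}$.

\item $S$ is not free and $U$ is torsion-free. The action of $U$ on $K$ extends to
a continuous action on $K_j$ by $u(r_{z,m})=r_{uz,m}$. Extend this by Lemma
\ref{local}(1). Then $q(z)$ is finite for each $\si$-fixed $z$.

\item $U$ has torsion. Let $\varepsilon$ be the image of a basic involution.
Conjugate it by an element of $\Gal(\Om_S/K)$ so that
$\varepsilon(r_{z,m})=r_{\varepsilon z,m}$ whenever $\varepsilon z\neq z$; for this
it suffices to change the sign of one root in each pair where the equation fails.
If $\varepsilon z=z$, then $\varepsilon(r_{z,m})=\pm r_{z,m}$ according to the sign
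of $z-a_m$ in the real closed field fixed by $\varepsilon$. This sign is constant
for large $m$. Do this for both basic involutions, and apply Lemma
\ref{local}(2). For large $m$, the signed permutation of $(r_{z,m})_{z\in O_j}$
induced by each basic involution is independent of $m$. The same then holds for
every element of $U$, in particular for $\si$. So $q(z)$ is finite or cofinite for
each $\si$-fixed $z$.
\end{itemize}

The $\rho_j$ converge pointwise to a continuous action, which is a local extension
because the classes $J_S(\iota)$ are compact. It agrees with $\rho_j$ on $K_j$, so
it has the stated property.
\end{proof}

\begin{proposition}\label{build}
The action of $E$ on $\Om$ can be chosen so that $F=\Om^N$ is pseudofinite and
$\Gal(\Om/F)=N$. If $k$ is countable of characteristic zero, we can also arrange
that every automorphism of $F$ preserving $F\cap k$ is induced by an element of
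$G$.
\end{proposition}

\begin{proof}
We make the following choices in the construction.

\smallskip\noindent\emph{The Galois group.} At level $1$ use the representatives
$\{x\}$ with $x=(1,i)$. If $i$ is a positive integer, take a polynomial of degree
$i$ over $k_0(x)$, where $k_0$ is the prime field, whose Galois group over $k(x)$
is $\Sym(i)$. One exists because symmetric groups are regular over every field
\cite[\S16.2]{FJ}. Extend $\si$ so that it acts on the roots as an $i$-cycle. Then
$N$ will act faithfully, so $F$ will be perfect with absolute Galois group $N$.

\smallskip\noindent\emph{Rational points.} At level $n\geq2$, let $S'$ run over
the representatives of size $n-1$. There are at most $\kappa$ irreducible
polynomials $f\in\Om_{S'}[Z,Y]$ with $\si$-fixed coefficients and
$\partial f/\partial Y\ne0$. Assign to them distinct ordinals $i_f<\kappa$, larger
than the indices of the layers meeting $S'$. The sets $S=S'\cup\{(1,i_f)\}$ are
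free and lie in distinct orbits, so we may include them among the representatives.
Lemma \ref{points}, with $t=(1,i_f)$, gives a $\si$-fixed $u\in B_S$ such that
$f(u,Y)$ is irreducible over $B_S$. Extend $\si$ to $\Om_S$ so that it fixes a
root of $f(u,Y)$.

Every absolutely irreducible polynomial in two variables over $F$ is one of these
polynomials $f$, after applying an element of $G$ and possibly exchanging the
variables. So every absolutely irreducible plane curve over $F$ has an $F$-point.
By \cite[Theorem 11.2.3]{FJ} this implies that $F$ is PAC, and the first assertion
follows.

\smallskip\noindent\emph{Labels.} Now let $k$ be countable of characteristic zero.
At each representative $S$, the requirements above concern the action on a finite
set. So we may apply Lemma \ref{labels} at every representative, without
disturbing them, before passing to the next level. Fix a surjection
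$j\mapsto\gamma_j$ from $\kappa\m\{0\}$ onto $G$. For $S=\{x\}$ give $x$ the label
$0$. For $S=\{x,y\}$, where $x=(g,i)$, $y=(h,j)$ and $i<j$, give $x+2y$ the label
$$1\ \text{ if } h=g;\qquad 2\ \text{ if } i=0\text{ and }h=g\gamma_j\neq g;
\qquad 3\ \text{ otherwise.}$$
No other labels are prescribed.

For $z\in F$ we have $m\in q(z)$ exactly when $z-a_m$ is not a square in $F$. So
labels are preserved by all automorphisms of $F$, and in particular by $G$. Our
prescriptions are $G$-invariant. Hence they, and the conclusions of Lemma
\ref{labels}, hold at every nonempty $S$.

Let $\alpha\in\Aut(F)$ preserve $F\cap k$. It preserves $X$, which is the set of
elements of $F\m k$ with label $0$. For $x,y\in X$, the element $x+2y$ has label
$1$, $2$ or $3$ exactly when the layer of $x$ precedes that of $y$. So $\alpha$
induces an automorphism of the well-ordered set of layers, and therefore preserves
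each layer. By label $1$, there is a permutation $\beta$ of $G$ with
$\alpha(g,i)=(\beta(g),i)$ for all $g,i$. By label $2$,
$\beta(g\gamma)=\beta(g)\gamma$ for all $g,\gamma\in G$. Thus $\beta$ is a left
translation. Composing with an element of $G$, we may assume that $\alpha$ fixes
$X$ pointwise.

As $k$ is algebraic over $F\cap k$, the map $\alpha$ now preserves supports. It
also preserves labels, so it fixes every element whose support is free. Given
$z\in F$ with support $S$, choose $y\in X$ in a layer not meeting $S$. Then $z+y$
has the free support $S\cup\{y\}$. So $\alpha$ fixes $z+y$ and $y$, hence $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1). Take the pair given by Proposition \ref{necessary}, and let $\varphi$
be restriction to $k_0^a$. Involutions move $\sqrt{-1}$, so (2) holds.

Assume (2), and let $E$ act on $k=k_0^a$ through $\varphi$. Proposition
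\ref{build} gives a pseudofinite field $F$ with $F\cap k=k^N$, so $F\models T$.
Since $X\subseteq F$, the group $G$ acts faithfully on $F$. Every automorphism of
$F$ preserves $F\cap k$, so in characteristic zero we obtain $\Aut(F)=G$. Finally,
(3) clearly implies (1).
\end{proof}

\begin{corollary}\label{all}
For any group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ acts faithfully on a quasi-finite field.
\item $G\cong E/N$ for an admissible pair $(E,N)$ with $N\cong\Zh$.
\item $G$ is the automorphism group of a pseudofinite field.
\end{enumerate}
\end{corollary}

\begin{proof}
Proposition \ref{necessary} shows that (1) implies (2). Given (2), let $E$ act on
$\Q^a$ with $E^+$ acting trivially and the remaining elements, if any, by complex
conjugation. Then Proposition \ref{build} gives (3), which implies (1).
\end{proof}

\section{Permutation Groups and Tournaments}\label{tourn}

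Following \cite[\S4]{BH}, call a $p$-ary relation a \emph{$p$-tournament} if it
contains exactly one cyclic shift of each $p$-tuple of distinct elements. Such
relations are used there to exclude symmetries. We show that no further
obstruction exists.

For a group $G$ acting on a set $Y$, consider the condition
\begin{itemize}
\item[$(*)$] an element of $G$ preserving a finite subset of $Y$ fixes it
pointwise.
\end{itemize}
This holds if and only if $G$ preserves a $p$-tournament on $Y$ for each prime
$p$. Indeed, if $(*)$ fails then some element has a cycle of prime length $p$, and
cannot preserve a $p$-tournament. If $(*)$ holds, then the group of cyclic shifts
acts freely on the set of $G$-orbits of $p$-tuples of distinct elements, and the
union of a transversal is an invariant $p$-tournament.

\begin{theorem}\label{perm}
Let $M$ be a pseudofinite field which, for each prime $p\neq\ch(M)$, omits some
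root of unity of $p$-power order. Let $G$ act on $Y$. Then $(*)$ holds if and only
if there are $F\succ M$, an action of $G$ on $F$ over $M$, and a $G$-equivariant
injection $Y\to F$.
\end{theorem}

\begin{proof}
The necessity of $(*)$ is the theorem of \cite{BH}, in the form proved in
\cite{BC}: for such $M$, algebraic and definable closure agree on subsets of $F$
containing $M$. If $g$ preserves a finite subset of $F$, it fixes the elementary
symmetric functions of this set. Each point of the set is algebraic over these,
hence definable over them and $M$, and so is fixed by $g$.

For the converse, $M$ may be any pseudofinite field. Let $k=M^a$, let
$N=\Gal(k/M)$ have topological generator $\si$, and put $E=G\times N$. Let $X$ be
the disjoint union of $Y$ and the cardinal $\kappa=|k|$. Here $G$ acts trivially
on $k$ and $\kappa$, and $N$ acts trivially on $X$. We construct continuous actions
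of level $n$ in which $G_S$ acts trivially on $\Om_S$ whenever $|S|\le n$.

Let $|S|=n$. By $(*)$, $G_S\le G_V$ for all $V\subseteq S$, so by induction $G_S$
acts trivially on $B_S$. Hence any extension of $\si$ to $\Om_S$, together with
the trivial action of $G_S$, defines an action of $E_S=G_S\times N$ as required in
Lemma \ref{glue}(1). Choose these extensions as in the paragraph on rational
points in Proposition \ref{build}, using the sets $S'\cup\{i_f\}$ with
$i_f\in\kappa$ larger than all elements of $S'\cap\kappa$.

Then $F=\Om^N$ is perfect and PAC, it contains $Y$, and $F\cap k=M$. The
restriction map from $\Gal(\Om/F)$ to $\Gal(k/M)$ is an isomorphism. A regular
extension of perfect PAC fields with this property is elementary
\cite[Corollary 20.3.4]{FJ}, so $M\prec F$.
\end{proof}

\section{Consequences and Questions}

Complete theories of pseudofinite fields of characteristic zero are parametrized
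by elements $\si_0\in\Gal(\Q^a/\Q)$, with $\Lambda_T$ the closed subgroup
generated by $\si_0$. As in \cite{BH}, ``almost all'' refers to Haar measure.

\begin{corollary}\label{almost}
Let $T$ be a complete theory of pseudofinite fields of characteristic zero. Every
torsion-free group is the automorphism group of a model of $T$. For almost all
$T$, no other group acts faithfully on a model of $T$.
\end{corollary}

\begin{proof}
For the first statement apply Theorem \ref{main} to $E=G\times\Zh$, with $\varphi$
trivial on $G$.

For each prime $p$ there are infinitely many linearly disjoint real cyclic
extensions of $\Q$ of degree $p$. So for almost all $T$ and every $p$, some
continuous character $\chi:\Gal(\Q^a/\Q)\to\Z/p\Z$ vanishes on all involutions but
not on $\Lambda_T$. Let $E,N,\varphi$ be as in Theorem \ref{main}, and suppose
$N\le U\le E$ with $[U:N]=p$. The character $\chi\varphi$ is nontrivial on $N$, so
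$U$ is not topologically generated by involutions. By Lemma \ref{compact} its
Sylow subgroups are procyclic. But $\chi\varphi$ and the quotient map $U\to U/N$
together map $U$ onto $(\Z/p\Z)^2$, a contradiction.
\end{proof}

Over an elementary submodel the answer does not depend on the theory. This
contrasts with the finite Galois groups of \cite{BH,BC}, which are governed by the
roots of unity.

\begin{corollary}
Let $M$ be a countable pseudofinite field of characteristic zero. The groups
$\Aut(F/M)$, for $F\succ M$, are exactly the torsion-free groups.
\end{corollary}

\begin{proof}
If $F\succ M$ then $F^a=F\otimes_MM^a$. So $\Aut(F/M)$ embeds in $\Aut(F^a/M^a)$,
which is torsion-free. Conversely, apply Proposition \ref{build} with $k=M^a$,
$N=\Gal(k/M)$ and $E=G\times N$, where $G$ acts trivially on $k$. Then
$\Aut(F/M)=G$, and $M\prec F$ as in Theorem \ref{perm}.
\end{proof}

\begin{corollary}
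A finite group is the automorphism group of a pseudofinite field if and only if
all its Sylow subgroups are cyclic, or it is dihedral (including
$(\Z/2\Z)^2$).
\end{corollary}

\begin{proof}
We use Corollary \ref{all}. Necessity follows from Lemma \ref{compact}. The
dihedral group of order $2m$ is the quotient of $\Zh\rtimes\Z/2\Z$ by $m\Zh$. By
the theorem of H\"older, Burnside and Zassenhaus, a group with cyclic Sylow
subgroups has the form $\Z/m\Z\rtimes\Z/n\Z$ with $m,n$ coprime. Let
$A=\prod_{p\mid m}\Z_p$ and $A'=\prod_{p\nmid m}\Z_p$. By Hensel's lemma the
action of $\Z/n\Z=A'/nA'$ on $A/mA$ lifts to $A$. Take the torsion-free group
$E=A\rtimes A'$, and $N=mA\times nA'$.
\end{proof}

\begin{example}
Let $P$ be a countable torsion-free group which is not left-orderable, such as the
fundamental group of the Hantzsche--Wendt flat $3$-manifold. Then $P$ and
$\Z/2\Z$ both embed in $\Aut(\C)$, but $P\times\Z/2\Z$ acts faithfully on no
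algebraically closed field.
\end{example}

\begin{example}
For $m\geq2$ and odd $n\geq665$, the free Burnside group $B(m,n)$ is the
automorphism group of a pseudofinite field. Indeed, by Adian \cite{Adian} it is
the quotient of a torsion-free group by a central infinite cyclic subgroup. Let
$E$ be the pushout of this central extension along $\Z\to\Zh$. The preimage of a
finite cyclic subgroup of $B(m,n)$ is infinite cyclic in the original extension,
so it is isomorphic to $\Zh$ in $E$. Thus $E$ is torsion-free, and Corollary
\ref{all} applies.
\end{example}

Two cases lie outside these results. In characteristic $p$, Theorem \ref{main}
describes the subgroups of automorphism groups, but the full group always contains
the Frobenius map as a central element of infinite order.

\begin{question}
Which groups with a distinguished central element arise as
$(\Aut(F),\ x\mapsto x^p)$ for a pseudofinite field $F$ of characteristic $p$?
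\end{question}

Our construction also needs an infinite supply of indeterminates.

\begin{question}
Which countable groups act faithfully on an algebraically closed field of finite
transcendence degree?
\end{question}

\end{document}
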